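# Bounds for the Castelnuovo–Mumford regularity of saturations

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We bound the regularity of every graded module that can be built from matrices of degree at most $d$ in $n$ variables by taking images, preimages and saturations with respect to arbitrary ideals. For a bounded number of nested saturations, the exponent of $d$ is at most $\varphi^n$ times a polynomial in $n$, where $\varphi$ is the golden ratio. This lowers the classical rate $2^n$ for homogenizations, elimination ideals, tangent cones and radicals. The same rate holds for all components of a suitable primary decomposition, including the embedded ones.*

## 1. Introduction

Hermann [He] solved linear equations over $S=k[x_1,\ldots,x_n]$ by removing one variable at a time, and each step squares the degree bound. The same growth appears in the estimates for the Castelnuovo–Mumford regularity, which governs reverse lexicographic Gröbner bases in generic coordinates [BS]. For a homogeneous ideal $I$ generated in degrees at most $d$, one has
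$$\operatorname{reg}(I)\le (2d)^{2^{n-2}}.$$
This is due to Galligo [Ga] and Giusti [Gi] in characteristic zero and to Caviglia and Sbarra [CS] in general. Chardin, Fall and Nagel [CFN] sharpened it and extended it to modules, with an exponent that depends on the dimension of the support.

Many of the ideals one wants to compute do not come with generators of small degree. Homogenizations, elimination ideals and primary components are obtained from the input by saturation. For the first two, one has Dubé's bound [Du] for arbitrary Gröbner bases,
$$2\left(d^2/2+d\right)^{2^{n-1}},$$
and its dimension-dependent refinement [MR]. For the radical, Liang [Li] deduced from work of Hoa that
$$\operatorname{reg}(\sqrt I)\le d^{(n-1)2^{\dim S/I-1}}.$$
Doubly exponential growth is unavoidable [MM], even for minimal primes [Ch]. Yap's examples [Ya] have an exponent of about $2^{n/2}$.

We show that in all these problems the base $2$ can be replaced by $\varphi=(1+\sqrt5)/2$.

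A *construction* is a finite rooted tree in which each node carries a graded submodule $K$ of a graded free $S$-module $F$ of finite rank. The submodule is obtained from those at the children by one of the following rules:

- (a) $K=F$ (no children);
- (b) $K=K_1\oplus K_2\subset F_1\oplus F_2=F$;
- (c) $K=\psi(K_1)$, for a map $\psi:F_1\to F$ of degree zero;
- (d) $K=\psi^{-1}(K_1)$, for a map $\psi:F\to F_1$ of degree zero;
- (e) $K=K_1:_F\mathfrak a^\infty$, where $F=F_1\ne0$ and $\mathfrak a\neq0$ is any homogeneous ideal.

Sums, intersections and kernels are combinations of these rules. The construction has *degree at most $d$*, where $d\ge1$, if all its free modules are generated in degrees between $0$ and $d$. Its *size* is the sum of the ranks of the free module at the root, of the targets of the maps $\psi$, and of the free modules at the nodes (e). Its *nesting number* is the largest number of nodes (e) on a branch.

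No condition is imposed on the ideals $\mathfrak a$. For instance, if $I$ has any number of generators of degree at most $d$, then $I:\mathfrak a^\infty$ has a construction of degree at most $d$, size $3$ and nesting number $1$.

The proof has two steps. First we carry out Hermann's reduction along a line instead of at a point. This treats two variables at the cost of one, and letting consecutive lines overlap gives the Fibonacci recursion.

The second step deals with saturations. One can write $K:\mathfrak a^\infty=K:g$, but $g$ has doubly exponential degree, and treating it as input would give the rate $\varphi^{2n}>2^n$. Instead we take $g=g_1\cdots g_n$, where $g_c$ removes components of codimension $c$ and involves only $x_c,\ldots,x_n$. The factor $g_c$ then enters the recursion only at stage $c$, when the degrees have already reached its size. Its factors are equations of projecting cones, a classical device (see [Mu]).

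**Theorem.** *Let $k$ be any field. If $K\subset F$ has a construction of degree at most $d$, size at most $r$ and nesting number at most $p$, then*
$$\operatorname{reg}(K)\le \left(136\,r^2d\right)^{\binom{n+p}{p}\varphi^{n-1}}.$$
*Moreover, let $I\subset S$ be generated by polynomials of degree at most $d$, where $d\ge2$. With absolute implied constants:*

(i) *The homogenization of $I$, its elimination ideals and the ideal of its tangent cone at the origin are generated in degrees at most $d^{O(n\varphi^n)}$.*

(ii) *If $k$ is infinite, the same bound holds for the reduced degree reverse lexicographic Gröbner basis of $I$ in generic coordinates.*

(iii) *If $k$ is algebraically closed and $I$ is homogeneous, then $\sqrt I$ and all associated primes of $I$ have regularity at most $d^{O(n^2\varphi^n)}$. Furthermore, $I$ has a minimal primary decomposition whose components have regularity at most $d^{O(n^3\varphi^n)}$.*

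Corollary 3.5 is a version whose exponent depends on the dimension of the support, as in [CFN]. We do not prove that $\varphi$ is optimal (see Remark 4.5).

## 2. Degree bounds along a linear space of dimension at most 1

Let $k$ be algebraically closed, let $T$ be a standard graded polynomial ring over $k$, and let $i\in\{1,2\}$ with $i\le\dim T$. Given a linear space $L\subset\operatorname{Proj}T$ of dimension $i-1$, choose coordinates so that $T=A[y_1,\ldots,y_i]$ and the ideal $I_L$ is generated by the variables of the polynomial ring $A$. A bar denotes reduction modulo $I_L$.

Let $G$ be a graded free $T$-module and $\rho,e\ge1$. A graded submodule $N\subset G$ has *type $(\rho,e,b)$* if $N=\pi(\ker\Theta)$, where:

- $\Theta:G\oplus W\to W'$ is a degree zero map of finite graded free modules, and $\pi$ is the projection to $G$;
- $\Theta$ has at most $\rho$ rows, and its entries have degree at most $e$;
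- $G\oplus W$ is generated in degrees at most $b$.

**Proposition 2.1.** *Let $\chi:G\to Q$ be a degree zero map to a finite graded module. Let $N\subset\ker\chi$ have type $(\rho,e,b)$, and assume that $\ker\chi/N$ has codimension at least $i$. Then there are closed sets $Z\subset Z'\subsetneq\operatorname{Proj}T$, with $\operatorname{codim}Z\ge i$, such that the following holds whenever $L\cap Z=\emptyset$ and $L\not\subset Z'$.*

*If $v\in I_L^aG$ is homogeneous, $\chi(v)\in I_L^{a+1}Q$ and $\mu:=\deg v-a\ge b+3\rho e$, then*
$$v\equiv\sum_u u\,v_u\pmod{I_L^{a+1}G}\qquad\text{with } v_u\in N_\mu,$$
*where $u$ runs over the monomials of $A$ of degree $a$ that occur in $v$.*

The proof rests on the following form of Cramer's rule.

**Lemma 2.2.** *Let $\Theta$ be a degree zero map of finite graded free $T$-modules with at most $\rho$ rows, with entries of degree at most $e$, and with source generated in degrees at most $b$.*

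(i) *For every $L$, the module $\ker\overline\Theta$ is free and generated in degrees at most $b+\rho e$.*

(ii) *There are a closed set $Y$ of codimension at least $2$ and a form $h\ne0$ with the following property. If $L\cap Y=\emptyset$ and $\overline h\ne0$, then $(\ker\Theta)_\mu\to(\ker\overline\Theta)_\mu$ is onto for $\mu\ge b+3\rho e$.*

*Proof of Lemma 2.2.* Choose a maximal set of independent rows of $\Theta$. Write their maximal minors as $h\beta_J$, where $J$ is a set of columns and $h$ is the greatest common divisor of the minors. The nonzero forms $\beta_J$ have degree at most $\rho e$.

If $\beta_J\ne0$ and $l\notin J$, Cramer's rule gives $w_{J,l}\in\ker\Theta$ whose $l$-th coordinate is $\beta_J$ and whose other nonzero coordinates lie in $J$. These vectors have degree at most $b+\rho e$, and they span the kernel over the fraction field.

Apply this over $\overline T$. The module $\ker\overline\Theta$ is free because $\dim\overline T\le2$. Its elements of degree at most $b+\rho e$ span it generically, so it has no basis element of larger degree. This proves (i).

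For (ii), let $Y$ be the common zero set of the coprime forms $\beta_J$. Take $w=(w_l)\in\ker\overline\Theta$ and $J$ with $\overline{\beta_J}\ne0$. Then
$$\overline{\beta_J}\,w-\sum_{l\notin J}w_l\,\overline{w_{J,l}}$$
is a relation among the columns $J$ of $\overline\Theta$. These columns are independent because $\overline{h\beta_J}\neq0$, so the relation is zero. Hence $\overline{\beta_J}w$ lifts to $\ker\Theta$.

The forms $\overline{\beta_J}$ have no common zero on $L$. Their ideal therefore contains a system of parameters of degree $\rho e$, and so all forms of degree at least $2\rho e$. Now (ii) follows from (i). $\square$

*Proof of Proposition 2.1.* Let $Z$ be the union of $Y$, the support of $\ker\chi/N$, and the loci where the sheaf of $Q$ or of $\operatorname{coker}\chi$ has projective dimension at least $2$. Let $Z'$ be the union of $Z$, $V(h)$, and the loci where one of these two sheaves is not locally free.

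For either sheaf, $\mathcal Tor_1(-,\mathcal O_L)$ is torsion and locally embeds in a free $\mathcal O_L$-module, so it vanishes. In particular, the equations of $L$ form a regular sequence on $\widetilde Q$ along $L$, and
$$\operatorname{gr}_{I_L}\widetilde Q=\widetilde Q|_L\otimes_kA.$$

Write the class of $v$ in $I_L^aG/I_L^{a+1}G$ as $\sum u\,q_u$, with $q_u\in\overline G_\mu$. Since $\chi(v)\in I_L^{a+1}Q$, each $q_u$ maps to zero in $\widetilde Q|_L(\mu)$. The vanishing for $\operatorname{coker}\chi$ shows that $(\operatorname{im}\chi)^\sim|_L$ injects into $\widetilde Q|_L$. Thus $q_u$ is a section of the image of $(\ker\chi)^\sim|_L(\mu)=\widetilde N|_L(\mu)$, and hence of $(\pi\ker\overline\Theta)^\sim(\mu)$.

Consider the exact sequence
$$0\to\ker(\overline\Theta|_{\overline W})\to\ker\overline\Theta\to\pi\ker\overline\Theta\to0.$$
By Lemma 2.2 (i), the first two modules are free and generated in degrees at most $\mu$. After sheafifying and twisting by $\mu$, the first has no $H^1$, and the sections of the second are $(\ker\overline\Theta)_\mu$. So $q_u\in\pi(\ker\overline\Theta)_\mu$. By Lemma 2.2 (ii), it lifts to some $v_u\in N_\mu$. $\square$

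## 3. Regularity bounds for modules obtained by saturation

Constructions and regularity are compatible with extension of the field. In the proofs of this section we may therefore assume that $k$ is algebraically closed.

A choice of coordinates gives ideals $I_j=(x_{j+1},\ldots,x_n)$, subrings $S_j=k[x_{j+1},\ldots,x_n]$ and a flag $\Lambda_j=V(I_j)\cong\mathbb P^{j-1}$, with $\Lambda_0=\emptyset$. Both $I_j$ and $S_j$ depend only on $\Lambda_j$.

For a finite graded module $M$, let $M_{[c]}$ be its largest submodule of codimension at least $c$, with $M_{[n+1]}=0$. Let $a_0(M)$ be the top degree of $M_{[n]}=H^0_{\mathfrak m}(M)$. Writing $\lambda$ for length, the arithmetic degree of $M$ in codimension $c$ (see [BM]) is
$$\operatorname{adeg}_c(M)=\sum_{\operatorname{ht}P=c}\lambda\big(H^0_P(M_P)\big)\deg P .$$
If $M_{[c]}$ is finite over $S_c$, this is its rank over $S_c$.

**Lemma 3.1.** *Given $M$, there are closed sets $Y_j\subset\mathbb P^{n-1}$ of codimension at least $j$, for $1\le j\le n$, such that the following holds whenever $\Lambda_i\cap Y_i=\emptyset$ for $1\le i\le j$.*

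(i) *$M_{[c]}$ is finite over $S_j$ for all $c\ge j$.*

(ii) *Let $j<n$ and let $\mathfrak a\neq0$ be a homogeneous ideal. For $1\le c\le j+1$ there are forms $g_c\in S_{c-1}$, of degree at most $\operatorname{adeg}_c(M)$, which are nonzerodivisors on $M/H^0_{\mathfrak a}(M)$ and satisfy*
$$g_1\cdots g_c\,H^0_{\mathfrak a}(M)\subset M_{[c+1]}.$$

*Proof.* For each pair $P\not\subset P'$ of associated primes of $M$, choose a point $q\in V(P')\setminus V(P)$. Let $C_{P,P'}$ be the union of $q$ and the lines joining it to $V(P)$. Let $Y_j$ be the union of the sets $V(P)$ with $P\in\operatorname{Ass}M$ and $\operatorname{ht}P\ge j$, and of the sets $C_{P,P'}$ with $\operatorname{ht}P=j+1$. Then (i) is clear.

Let $P\in\operatorname{Ass}M$ have height $c$, where $1\le c\le j+1$. The ring $S/P$ is finite over $S_{c-1}$, so $P\cap S_{c-1}$ is generated by a form $f_P$ of degree at most $\deg P$. If $P\not\subset P'$, then $\Lambda_{c-1}$ misses $C_{P,P'}$. Hence $f_P(q)\ne0$, and $f_P\notin P'$.

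Set
$$g_c=\prod f_P^{\lambda(H^0_P(M_P))},$$
the product being over the associated primes of height $c$ that contain $\mathfrak a$. The associated primes of $M/H^0_{\mathfrak a}(M)$ are those of $M$ that do not contain $\mathfrak a$, and $g_c$ lies in none of them.

We have $H^0_{\mathfrak a}(M)\subset M_{[1]}$. Suppose that $g_1\cdots g_{c-1}H^0_{\mathfrak a}(M)\subset M_{[c]}$. At a prime $P$ of height $c$, this submodule lies in $H^0_P(M_P)$, and it vanishes unless $P\supset\mathfrak a$. So $g_c$ kills it there, and the inclusion follows by induction. $\square$

Let $F$ be a graded free module generated in non-negative degrees. For homogeneous $v\in F$, set
$$\deg_j(v)=\deg v-\max\{a\mid v\in I_j^aF\},\qquad \deg_j(0)=-\infty .$$
Thus $\deg_n=\deg$, and maps of degree zero do not increase $\deg_j$.

For $\Delta=(\Delta_1,\ldots,\Delta_n)$, let $F^j_\Delta$ be the span of the homogeneous elements with $\deg_i\le\Delta_i$ for $1\le i\le j$. It depends only on $\Lambda_1,\ldots,\Lambda_j$, and $F^0_\Delta=F$. It is a free $S_j$-module with a monomial basis, of rank at most $\operatorname{rk}F\cdot\prod_{i\le j}(\Delta_i+1)$. For $j\ge1$ it is generated in degrees at most $\Delta_j$.

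The next lemma contains the recursion.

**Lemma 3.2.** *Let $K\subset F$ have a construction of degree at most $d$ and size at most $r$. Let $d\le e_1\le\cdots\le e_n$ be integers such that, at every node* (e) *and for every $j$,*
$$\sum_{c=1}^j\operatorname{adeg}_c(F_1/K_1)\le e_j.$$
*Set $\sigma_{-1}=\sigma_0=1$, and for $j\ge1$ set*
$$D_j=4r\,\sigma_{j-2}\,e_j,\qquad \sigma_j=(2D_j+1)\,\sigma_{j-1}.$$
*Then $\operatorname{adeg}_c(F/K)\le r\sigma_c$ for $1\le c\le n$, and $a_0(F/K)\le D_n$.*

*Proof.* Attach to each node the sequence $\Delta_j=D_j+te_j$, where $t$ is the number of its proper ancestors of kind (e). As $t\le r$, we have $D_j\le\Delta_j\le2D_j$. At each node write $F^j$ for $F^j_\Delta$. This module has rank at most $\sigma_j\operatorname{rk}F$ and is generated in degrees at most $d\sigma_j$.

We consider finitely many *reduction problems*. Each consists of submodules $U_0\subset U\subset H$ and a map $\psi:H\to H'$:

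1. At each node (c), take $H=F_1$, $H'=F$, $U=K_1$ and $U_0=K_1\cap\ker\psi$. This problem is *active* at every $j$.
2. At the root, for $1\le c\le n$, take $H=F$, $H'=0$, $U_0=K$ and $U/K=(F/K)_{[c]}$. This problem is active at every $j\le c$.

We choose the flag one step at a time, so that the following statement holds.

> $(R_j)$ For every problem active at $j$ and every homogeneous $v\in U$ with $\psi(v)\in H'^j$, there is $v^*\in H^j$ of the same degree with $v-v^*\in U_0$. However the flag is completed, $v^*$ can be chosen with $\deg_i v^*\le\deg_i v$ for all $i\ge j$.

The statement $(R_0)$ is trivial. We also require that $\Lambda_j$ miss the sets $Y_i$, $i\geq j$, that Lemma 3.1 attaches to the quotient $F/K$ at each node.

*Step 1. Approximation in codimension one.* Suppose that $j<n$, that $\Lambda_1,\ldots,\Lambda_j$ have been chosen and that $(R_j)$ holds. Starting from the leaves, we define at each node an $S_j$-submodule $K^j\subset K\cap F^j$ such that
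$$\operatorname{codim}_{S_j}\,(K\cap F^j)/K^j\ge2. \tag{1}$$

In cases (a), (b) and (d), take $F^j$, $K_1^j\oplus K_2^j$ and $\{v\in F^j\mid\psi(v)\in K_1^j\}$ respectively. Then (1) is immediate.

In case (c), $(R_j)$ gives $K\cap F^j=\psi(K_1\cap F_1^j)$. So $K^j=\psi(K_1^j)$ satisfies (1).

In case (e), apply Lemma 3.1 to $F_1/K_1$ and set $g=g_1\cdots g_{j+1}$. For $c>i$ we have $g_c\in S_i$, so multiplication by $g_c$ does not change $\deg_i$. Hence $g$ raises $\deg_i$ by at most $e_i$, and $gF^j\subset F_1^j$. Set
$$K^j=\{v\in F^j\mid gv\in K_1^j\}.$$
Since $g$ is a nonzerodivisor on $F/K$, we have
$$K^j\subset (K_1:g)\cap F^j\subset K\cap F^j .$$
Multiplication by $g$ embeds the first quotient in $(K_1\cap F_1^j)/K_1^j$ and the second in $(F_1/K_1)_{[j+2]}$. The latter module is finite over $S_j$ and has codimension at least $2$ over it. This proves (1).

Each $K^j$ is a projection of the solution module of a linear system over $S_j$. The system has one vector equation
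$$v=\psi(v_1),\qquad \psi(v)=v_1\qquad\text{or}\qquad gv=v_1$$
for each node of kind (c), (d) or (e) in the subtree. It becomes homogeneous if, at each node (e), we lower by $\deg g$ the degrees of the modules at its descendants. There are at most $r\sigma_j$ scalar equations, with coefficients of degree at most $e_{j+1}$. Thus $K^j$ has type
$$(r\sigma_j,\ e_{j+1},\ d\sigma_j). \tag{2}$$
At a node (c), the module $K_1^j\cap\ker\psi$ has the same type: use the equation $\psi(v_1)=0$.

*Step 2. The sets to be avoided.* For $1\le j\le n$, set $l=\max\{j-2,0\}$ and $i=j-l$. Suppose that $\Lambda_1,\ldots,\Lambda_l$ have been chosen and that $(R_l)$ holds. For each problem active at $j$, set
$$T=S_l,\qquad G=H^l,\qquad Q=G/(U\cap G)\oplus H'^l,\qquad\chi(v)=([v],\psi(v)).$$
Take $N=K_1^l\cap\ker\psi$ for a problem of the first kind, and $N=K^l$ for one of the second kind. In both cases $N\subset U_0$.

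The module $\ker\chi/N$ has codimension at least $i$. For the first kind this follows from (1). For the second we also use that $(F/K)_{[c]}$ is finite over $S_l$, of codimension at least $c-l\ge i$.

Let $Z_j\subset Z_j'\subsetneq\operatorname{Proj}S_l$ be the unions, over these problems, of the sets given by Proposition 2.1. By (2), the threshold in that proposition is
$$d\sigma_l+3r\sigma_le_{l+1}\le D_j. \tag{3}$$

*Step 3. Choice of $\Lambda_j$.* Suppose that $\Lambda_1,\ldots,\Lambda_{j-1}$ have been chosen and that $(R_0),\ldots,(R_{j-1})$ hold. The sets of Step 2 with index $j$ are then defined, and so are those with index $j+1$ if $j<n$. Choosing $\Lambda_j\supset\Lambda_{j-1}$ amounts to choosing a point $z_j\in\operatorname{Proj}S_{j-1}$. We take it outside the following sets:

- the projections from $\Lambda_{j-1}$ of the sets $Y_i$ with $i\ge j$;
- $Z'_{j+1}$, if $j<n$;
- $Z_1'$ if $j=1$, and the projection of $Z_j$ from $z_{j-1}$ if $j\ge2$.

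All of them have dimension less than $n-j=\dim\operatorname{Proj}S_{j-1}$, so the choice is possible.

The ideal $I_j\cap S_l$ now defines a point or a line $L\subset\operatorname{Proj}S_l$ that misses $Z_j$ and is not contained in $Z_j'$. Indeed, for $j=1$ it is $z_1$, and for $j\ge2$ it passes through $z_{j-1}\notin Z_j'$.

*Step 4. Proof of $(R_j)$.* Let $v$ be as in $(R_j)$. Applying $(R_{j-1})$, we may assume that $v\in H^{j-1}\subset G$.

Suppose that $\deg_jv>\Delta_j$, and set $a=\deg v-\deg_jv$. Then $v\in I_L^aG$. Since $v\in U$ and $\deg_j\psi(v)\le\Delta_j$, we also have $\chi(v)\in I_L^{a+1}Q$. By (3), Proposition 2.1 applies, and subtracting $\sum uv_u\in N$ lowers $\deg_jv$.

The new element lies in $U\cap G$ and has the same image under $\psi$. No $\deg_i$ with $i\ge j$ increases, because every monomial $u$ that was used already occurs in $v$. After finitely many such steps, $\deg_jv\le\Delta_j$.

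These steps may have raised $\deg_{j-1}v$, so we apply $(R_{j-1})$ once more. This brings $v$ back into $H^{j-1}$ without raising $\deg_i v$ for any $i\ge j$. The result lies in $H^j$, which proves $(R_j)$.

Finally, $(R_c)$ shows that $(F/K)_{[c]}$ is a quotient of the $S_c$-module $U\cap F^c$. Its rank is therefore at most $r\sigma_c$. For $c=n$, the module $F^n$ at the root vanishes in degrees above $D_n$. $\square$

To solve the recursion, define for $p\ge0$ and $j\geq1$
$$\alpha^{(p)}_j=1+s^{(p)}_{j-2}+s^{(p-1)}_j,\qquad s^{(p)}_j=\alpha^{(p)}_1+\cdots+\alpha^{(p)}_j,$$
where $s^{(p)}_0=s^{(p)}_{-1}=s^{(-1)}_j=0$. The generating series satisfy $(1-z-z^2)\,\alpha^{(p)}(z)=z+\alpha^{(p-1)}(z)$. Hence
$$\alpha^{(p)}(z)=\sum_{t=1}^{p+1}\frac{z}{(1-z-z^2)^t}.$$
In particular, the $\alpha^{(0)}_j$ are the Fibonacci numbers. The coefficient of $z^m$ in $(1-z-z^2)^{-1}$ is at most $\varphi^m$, so
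$$\alpha_n^{(p)}\le\sum_{t=0}^p\binom{n-1+t}{t}\varphi^{n-1}=\binom{n+p}{p}\varphi^{n-1}. \tag{4}$$

**Proposition 3.3.** *Let $K\subset F$ have a construction of degree at most $d$, size at most $r$ and nesting number at most $p$. Set $B=17r^2d$. Then*
$$\operatorname{adeg}_c(F/K)\le rB^{s_c^{(p)}}\quad(1\le c\le n),\qquad 2a_0(F/K)+1\le B^{\alpha_n^{(p)}}.$$

*Proof.* We use induction on $p$. The subtree rooted at the child of a node (e) has size at most $r$ and nesting number at most $p-1$. For $p\geq1$, the sequence $s^{(p-1)}_j$ is strictly increasing. By the induction hypothesis, Lemma 3.2 therefore applies with
$$e_j=2rd\,B^{s_j^{(p-1)}}.$$
This choice is also allowed for $p=0$, when there are no nodes (e). We obtain
$$2D_j+1\le17r^2d\,\sigma_{j-2}\,B^{s_j^{(p-1)}}.$$
Induction on $j$ gives $2D_j+1\le B^{\alpha_j^{(p)}}$ and $\sigma_j\le B^{s_j^{(p)}}$. $\square$

**Theorem 3.4.** *Let $k$ be any field, and let $K\subset F$ have a construction of degree at most $d$, size at most $r$ and nesting number at most $p$. Then $K$ and $F/K$ have regularity at most*
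$$\left(136\,r^2d\right)^{\binom{n+p}{p}\varphi^{n-1}}.$$

*Proof.* For a finite graded module $M$ and a general linear form $l$, one has $\operatorname{reg}M=\max\{a_0(M),\operatorname{reg}(M/lM)\}$. Hence, for general linear forms $l_1,\ldots,l_n$,
$$\operatorname{reg}(F/K)=\max_{0\le j\le n}a_0\big(F/(K+(l_1,\ldots,l_j)F)\big).$$
The submodule $K+(l_1,\ldots,l_j)F$ is an image of $K\oplus F(-1)^{\oplus j}$. It has a construction of degree at most $2d$, size at most $2r$ and nesting number at most $p$. Now apply Proposition 3.3, the estimate (4), and the inequality $\operatorname{reg}K\le\max\{d,\operatorname{reg}(F/K)+1\}$. $\square$

**Corollary 3.5.** *Let $M$ be a graded $S$-module of codimension $c\ge1$ and dimension $\delta$. Assume that $M$ has $r$ generators, and that its generators and relations have degrees between $0$ and $d$, where $d\ge1$. For every homogeneous ideal $\mathfrak a\ne0$,*
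$$\operatorname{reg}\big(M/H^0_{\mathfrak a}(M)\big)\le\left[1224\,c\,(rd)^{2c+1}\right]^{(\delta+2)\varphi^{\delta}}.$$

*Proof.* The Fitting ideal of $M$ has height $c$ and is generated in degrees at most $rd$. It contains a regular sequence $f_1,\ldots,f_{c-1}$ of forms of degree $rd$, and these forms annihilate $M$.

For a general flag, $S/(f_1,\ldots,f_{c-1})$ is free over $S_{c-1}$, of rank $(rd)^{c-1}$ and with generators of degree at most $(c-1)(rd-1)$. So $M$ has a presentation over $S_{c-1}$ with at most $(rd)^c$ generators, in which all generators and relations have degree at most $crd$.

In Lemma 3.1, the forms $g_1,\ldots,g_{c-1}$ are constants. Hence $H^0_{\mathfrak a}(M)=0:_Mg^\infty$ with $g=g_c\cdots g_n\in S_{c-1}$. Regularity can be computed over $S_{c-1}$, which has $\delta+1$ variables. Apply Theorem 3.4 with degree $crd$, size $3(rd)^c$ and $p=1$. $\square$

## 4. Regularity bounds for affine ideals and primary components

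Let $I\subset S$ be generated by polynomials $f_1,\ldots,f_s$ of degree at most $d$, not necessarily homogeneous. Let $J=I:\mathfrak a^\infty$ for some ideal $\mathfrak a\ne0$. The choice $\mathfrak a=S$ gives $J=I$. A superscript $h$ denotes homogenization with a new variable $x_0$.

**Corollary 4.1.** *One has*
$$\operatorname{reg}(J^h)\le(1224\,d)^{(n+2)\varphi^n}.$$
*If $k$ is infinite, then after a generic linear change of $x_1,\ldots,x_n$ this number also bounds the degrees in the reduced degree reverse lexicographic Gröbner basis of $J$.*

*Proof.* Since $J^h=(f_1^h,\ldots,f_s^h):(x_0\mathfrak a^h)^\infty$, Theorem 3.4 applies with $r=3$ and $p=1$.

The variable $x_0$ is a nonzerodivisor modulo $J^h$. So the ideal $J^h|_{x_0=0}$ of highest degree forms of $J$ has the same regularity as $J^h$. It also has the same initial ideal as $J$. By [BS], a homogeneous ideal in generic coordinates has the same regularity as its reverse lexicographic initial ideal. $\square$

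For $w\in\mathbb Z^n$, let $\operatorname{in}_w(f)$ be the sum of the terms of $f$ of highest $w$-weight.

**Corollary 4.2.** *Suppose that $|w_i|\le\omega$ for all $i$, where $\omega\ge1$ is an integer. Then $\operatorname{in}_w(J)$ is generated by the initial forms of the elements of $J$ of degree at most*
$$(3672\,\omega d)^{(n+3)\varphi^{n+1}}.$$
*For $\omega=1$, this number bounds the generating degrees of the ideals $J\cap k[x_{m+1},\ldots,x_n]$ and of the ideal $J^*$ of lowest degree forms of $J$.*

*Proof.* If $f$ has highest weight $b$, set $f^w=t^bf(t^{-w_1}x_1,\ldots,t^{-w_n}x_n)$. Extend $J$ along the flat map $S\to S[t,t^{-1}]$ given by $x_i\mapsto t^{-w_i}x_i$, and let $J^w$ be the contraction to $S[t]$. Then
$$J^w=(f_1^w,\ldots,f_s^w):(t\,\mathfrak a^w)^\infty,\qquad \deg f_i^w\le3\omega d.$$
By Corollary 4.1, $J^w$ is generated within the stated bound.

The ideal $J^w$ is homogeneous for the weights $w$ on the $x_i$ and $1$ on $t$. Passing to homogeneous components, we may take generators of the form $t^af^w$ with $f\in J$. Setting $t=0$ proves the first assertion.

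For $w=(-1,\ldots,-1)$ we obtain $J^*$. For $w=(1,\ldots,1,0,\ldots,0)$ with $m$ ones, the elimination ideal is the part of $J^w$ of weight zero, and it is generated by the generators of weight zero. $\square$

**Corollary 4.3.** *Let $k$ be algebraically closed, let $I$ be homogeneous and let $d\ge2$.*

(i) *The radical and the associated primes of $I$ have regularity at most $d^{O(n^2\varphi^n)}$.*

(ii) *There is a minimal primary decomposition $I=\bigcap Q_P$ with $\operatorname{reg}(Q_P)\le d^{O(n^3\varphi^n)}$ for every associated prime $P$.*

*Proof.* We may assume that $0\neq I\ne S$. Set $M=S/I$, and let $P\in\operatorname{Ass}M$ have height $c$. Proposition 3.3 with $p=0$ gives $\deg P\le d^{O(\varphi^c)}$.

Let $\mathfrak b_P$ be the ideal generated by the forms in $P$ of degree at most $\deg P$. The cones over general projections of a projective variety cut it out set-theoretically, and scheme-theoretically at its smooth points [Mu, proof of Theorem 1]. Thus $\sqrt{\mathfrak b_P}=P$ and $(\mathfrak b_P)_P=P_P$; this is also clear for $P=\mathfrak m$. So $P$ is a saturation of $\mathfrak b_P$, and Corollary 3.5 with $\delta=n-c$ gives the bound for $P$.

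By Bézout's theorem [BM, Proposition 3.5], the degrees of the minimal primes of $I$ add up to at most $nd^n$. Their intersection therefore has a construction of degree and size $d^{O(n)}$, with nesting number $1$. Theorem 3.4 completes the proof of (i).

For (ii), we first show that
$$P^\ell M_P\cap H^0_P(M_P)=0\qquad\text{for some }1\le\ell\le d^{O(c\varphi^c)}. \tag{5}$$
Choose coordinates so that $S/P$ is finite over $S_c$. Let $k'$ be an algebraic closure of the fraction field of $S_c$. Set $S'=k'[x_1,\ldots,x_c]$, and let $\mathfrak n$ be a maximal ideal of $S'$ lying over $P$. The map $S_P\to S'_{\mathfrak n}$ is faithfully flat with artinian closed fiber. It therefore suffices to prove the analogue of (5) for $I'=IS'$ at $\mathfrak n$. After a translation, $\mathfrak n$ is the ideal of the origin, and $I'$ is still generated in degrees at most $d$.

Set $J'=I':\mathfrak n^\infty$. Proposition 3.3, applied to the homogenized generators of $I'$, shows that $J'/I'$ has length $\nu\le d^{O(\varphi^c)}$. By Corollary 4.2, $J'^*$ is generated in degrees at most some $\gamma\le d^{O(c\varphi^c)}$.

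The $\mathfrak n$-adic filtration of $S'/I'$ induces a filtration of $J'/I'$ with associated graded module $J'^*/I'^*$. This module has length at most $\nu$ and is generated in degrees at most $\gamma$. Hence it vanishes in all degrees at least $\ell=\gamma+\nu$. Krull's intersection theorem now gives (5).

Let $Q_P$ be the $P$-primary component of $I+\mathfrak b_P^\ell$. It is a saturation of an ideal of height $c$ generated in degrees at most $d^{O(c\varphi^c)}$. Corollary 3.5 gives
$$\operatorname{reg}(Q_P)\le d^{O(c^2\varphi^c\,(n-c+2)\varphi^{n-c})}\le d^{O(n^3\varphi^n)}.$$

If $(\bigcap Q_P)/I$ were nonzero, it would have an associated prime $P\in\operatorname{Ass}M$. Its localization at $P$ would lie in $P^\ell M_P$ and meet $H^0_P(M_P)$ nontrivially, contradicting (5). So $I=\bigcap Q_P$. There is exactly one component for each associated prime, so the decomposition is minimal. $\square$

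**Remark 4.4.** (i) The bounds improve on those of [CFN], [Du] and [Li] in their growth with the number of variables or with the dimension. When these are small, the earlier estimates are better. We have not optimized the constants or the powers of $n$.

(ii) Applying a doubly exponential bound to its own output multiplies the exponents. In Theorem 3.4, a further level of saturation costs only a factor of at most $n+1$ in the exponent. The exponent remains $\varphi^{n+o(n)}$ as long as $p=o(n)$.

(iii) Dubé's bound holds for every monomial order and in all coordinates. Corollary 4.1 concerns one order in generic coordinates, and Corollary 4.2 depends on the size of the weights. Neither improves his bound for lexicographic Gröbner bases.

**Remark 4.5.** This paper proves upper bounds only. Together with [Ya], they place the base of the second exponent for homogenizations between $\sqrt2$ and $\varphi$. We have not determined this base, nor whether the factor $n$ in the exponent of Corollary 4.1 can be removed.
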